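\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\II}{{\mathcal I}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\fA}{{\mathfrak A}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\om}{\omega}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\rk}{\operatorname{rk}}

\title[Exceptional quotient singularities in all dimensions]{Exceptional quotient singularities:\\ a criterion in all dimensions\\ and the complete list}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and statement of main results}

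A Kawamata log terminal singularity $X$ is {\it exceptional} in the sense of Shokurov \cite{Sh} if no log canonical pair $(X,D)$ has two exceptional divisors of discrepancy $-1$. These singularities escape the inductive construction of complements, and one would like to list them. Markushevich and Prokhorov \cite{MP} proved that for $n\le3$ the quotient $\CC^n/G$ by a finite group without reflections is exceptional exactly when $G$ has no semiinvariants of degree $\le n$.

From $n=4$ on, this condition is only necessary. Prokhorov \cite{Pr} showed that $G$ must also be primitive. Cheltsov and Shramov proved that the two conditions together suffice for $n=4,5$, but not for $n=6$ \cite{CS1}. They settled the dimensions $6$ and $7$ by classification \cite{CS2}, treated the sporadic groups \cite{CS4}, and found one example in dimension $9$ \cite{CS3}. For arbitrary $n$, Tiep \cite{Ti} proved Thompson's conjecture \cite{Th} that there is a semiinvariant of degree $\le Cn$, but the constant $C$ is much too large to decide exceptionality. Our main result extends the criterion of \cite{MP} to every dimension.

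\begin{theorem}\label{main}
Let $G\subset GL_n(\CC)$, $n\ge2$, be a finite group without reflections. The singularity $\CC^n/G$ is exceptional if and only if $G$ acts irreducibly on the space of quadratic forms and has no semiinvariants of degree $\le n$.
\end{theorem}

Both conditions can be read off the character table. Dimension $9$ needs a geometric argument, because the example of \cite{CS3} is not the only one. That example is $\Gamma_0=E\rtimes Sp_4(3)\subset SL_9(\CC)$, where $E$ is the Heisenberg group of order $3^5$. Let $H=2^{1+4}_-.\fA_5$ be the maximal subgroup of index $27$ in $Sp_4(3)$, and put $\Gamma=E\rtimes H$.

\begin{theorem}\label{nine}
Let $G\subset GL_9(\CC)$ be a finite group without reflections. Then $\CC^9/G$ is exceptional if and only if the image of $G$ in $PGL_9(\CC)$ is conjugate to that of $\Gamma_0$ or of $\Gamma$.
\end{theorem}

We also obtain the complete classification: in all dimensions together, exactly $21$ collineation groups give exceptional quotients (Theorem \ref{list}).

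Section \ref{s-basic} collects reductions. Section \ref{s-nine} deals with dimension $9$. As in \cite{CS3}, we study the Hilbert polynomial of a minimal log canonical center, but inequalities for Buchsbaum rings replace the computer search. In Section \ref{s-simple} we construct semiinvariants of quasisimple groups from Sylow normalizers. Reduction modulo a prime was used for this purpose by Thompson \cite{Th}, with a prime not dividing $|G|$; our primes do divide it. That section depends on the classification of finite simple groups, on the tables \cite{At,HM}, and on the computations for sporadic groups in \cite{CS3,CS4}. The proofs are completed in Section \ref{s-list}.

\section{Basics on exceptional quotients and semiinvariants}\label{s-basic}

Let $V=\CC^n$, and let $R=\bigoplus R_k$ be its ring of polynomial functions. For $G\subset GL(V)$ we write $PG$ for the image in $PGL(V)$ and $d(G)$ for the least positive degree of a semiinvariant. Let $\lct(G)$ be the infimum of the log canonical thresholds of effective $G$-invariant $\QQ$-divisors $D\sim_\QQ-K_{\PP(V)}$. These numbers depend only on $PG$, so we adjoin scalars when convenient.

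\begin{theorem}[\cite{CS1}, see {\cite[Theorem 8]{CS3}}; \cite{Pr}]\label{known}
Let $G$ be finite and without reflections. Then $V/G$ is exceptional if and only if $(\PP(V),D)$ is Kawamata log terminal for all $D$ as above. In this case $G$ is primitive and $d(G)>n$.
\end{theorem}

We say that $G$ {\it preserves a Segre variety} if it preserves the set of decomposable tensors for some decomposition $V=V_1\otimes\dots\otimes V_m$ with $m\ge2$ and $\dim V_i\ge2$.

\begin{lemma}\label{segre}
If a finite group $G$ without reflections preserves a Segre variety, then $V/G$ is nonexceptional.
\end{lemma}

\begin{proof}
Suppose that $G$ permutes the factors intransitively (cf.\ \cite[Lemma 3.24]{CS1}). Then $V$ is a space of $a\times b$ matrices, $2\le a\le b$, and $G$ preserves the linear system of maximal minors. Let $D'$ be the average of the $G$-translates of one member. The divisor $bD'\sim_\QQ-K$ has multiplicity $\ge b$ along the base locus, which has codimension $b-a+1$. So Theorem \ref{known} applies.

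Otherwise all $V_i$ have the same dimension $a$, and we show that $d(G)\le a^m$. For $m=2$ take the determinant. In general, the invariants of $\prod SL(V_i)$ of degree $ak$ form the space $([k^a]^{\otimes m})^{\fS_{ak}}$, where $[k^a]$ is a rectangular Specht module. For $m=3$, $k=a$, this space is nonzero, since the partition is self-conjugate \cite{BB}. Multiply an eigenvector of $\fA_3$ by its image under a transposition. The product is $\fS_3$-invariant, so $[(2a)^a]$ has a cubic invariant. It also has a quadratic one, hence invariants of all degrees $m\ge2$. Thus $d(G)\le2a^2\le a^m$ for $m\ge3$.
\end{proof}

\begin{theorem}[see {\cite[Proposition 2.8]{GT}}]\label{reduction}
Let $G$ be finite and primitive, and suppose that it preserves no Segre variety. Then $G$ normalizes either an irreducible quasisimple group, or a Heisenberg group of dimension $n=p^k$, $p$ prime (with the scalars adjoined).
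\end{theorem}

\begin{lemma}\label{extend}
Let a normal subgroup $G_0\subset G$ have a semiinvariant of degree $d$ whose character is $G$-invariant. If $PG/PG_0$ has a cyclic subgroup of index $a$, then $d(G)\le ad$.
\end{lemma}

\begin{proof}
The cyclic subgroup has an eigenvector in the space of these semiinvariants. Multiply its $a$ translates.
\end{proof}

Let $\chi_k(g)$ be the trace of $g$ on $R_k$, so that $\sum\chi_k(g)x^k=\det(1-xg)^{-1}$, with the determinant taken on $R_1$. The space of semiinvariants of degree $n$ with character $\det$ has dimension equal to the average over $PG$ of
$$\varphi(g)=\chi_n(g)/\det g.$$

\begin{lemma}\label{molien}
Suppose that $|\chi_1(g)|\le c\le n$ for all nonscalar $g\in G$, and that
$$4\sqrt n\,|PG|\,t^{-n}(1-t)^{-c}(1-t^2)^{-(n-c)/2}<4^n$$
for some $0<t<1$. Then $G$ has a semiinvariant of degree $n$ with character $\det$. For $t=1/\sqrt2$ the condition reads $4\sqrt n\,|PG|(1+\sqrt2)^c<2^n$.
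\end{lemma}

\begin{proof}
If $g$ has order $k\ge2$ in $PG$, the series $\det(1-xg)^{-1}=\exp\sum_j\chi_1(g^j)x^j/j$ is majorized by $(1-x)^{-c}(1-x^k)^{-(n-c)/k}$. Evaluate at $x=t$, and use $\varphi(1)=\binom{2n-1}{n}\ge4^n/(4\sqrt n)$.
\end{proof}

\subsection{}\label{codes}
Index the coordinates on $\CC^{p^k}$ by $\FF_p^k$. A self-dual code $\cC\subset\FF_p^d$ has the weight enumerator
$$f_\cC=\sum_{(v_1,\dots,v_d)\in\cC\otimes\FF_p^k}x_{v_1}\cdots x_{v_d}.$$
We use the following facts from \cite{NRS}. For $p$ odd and $4\mid d$, self-dual codes exist, and $f_\cC$ is invariant under the Weil representation of $Sp_{2k}(p)$. If moreover $(1,\dots,1)\in\cC$, which can be arranged for $d=4p$, then $f_\cC$ is a semiinvariant of the whole normalizer of the Heisenberg group. For $p=2$ the Hamming code of length $8$ gives a semiinvariant of this normalizer.

\begin{proposition}\label{heis}
If $G$ normalizes a Heisenberg group of dimension $n=p^k\ge7$, $n\ne9$, then $d(G)\le n$.
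\end{proposition}

\begin{proof}
For $k\ge2$ this follows from \ref{codes}. Let $k=1$, and let $\psi$ be the character of $SL_2(p)$ on the Heisenberg invariants in $R_p$. Thus $\psi(g)$ is the average of $\chi_p$ over the Heisenberg coset of $g$. It equals $\chi_p(g)$ if $g$ fixes no nonzero vector of $\FF_p^2$.

If $x\in\FF_p^*$ has order $(p-1)/a>1$, then $\operatorname{diag}(x,x^{-1})$ acts as $(-1)^a$ times the permutation $v\mapsto xv$. Hence $\psi=(-1)^a\binom{2a}a$. A nonsplit torus acts by its regular representation with one character removed, so $\psi=0$ on its elements of order $\ge3$. Let $u\ne1$ be unipotent. For a suitable primitive $p$-th root of unity $\zeta$, the eigenvalues of $u$ are $1,\zeta^r,\zeta^r$, where $r$ runs over the nonzero squares. Those of $-u$ are $(-1)^{(p-1)/2}$ times $1,\zeta^r,-\zeta^r$. An element of the coset of $u$ has the eigenvalues of some $\zeta^iu$, or all $p$-th roots of unity. This gives $\psi(\pm u)=1$, and
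$$\sum_g\psi(g)=\psi(1)+\psi(-1)+2(p^2-1)+\frac{p(p+1)}2\sum_{x\ne\pm1}(-1)^a\binom{2a}a.$$
Here $\psi(1)+\psi(-1)\ge0$. The negative terms of the last sum come from the nonsquares $x$. Since $\binom{4a}{2a}\ge2\binom{2a}a$, they are outweighed by the terms of the $x^2$, unless $x^2=-1$. In that case $p\equiv5\pmod8$ and $\psi(-1)>0$. The two remaining terms are then outweighed by $\psi(1)\ge p^{-2}\binom{2p-1}p>p(p+1)\binom{(p-1)/2}{(p-1)/4}$, as $p\ge13$. So $\sum\psi(g)>0$.
\end{proof}

\section{Quotients $\CC^9/G$}\label{s-nine}

\subsection{}\label{setup}
The normalizer of $E$ is $\CC^*\Gamma_0$. Under $SL_2(3)\wr\fS_2\subset Sp_4(3)$ we have $R_1=W\otimes W$, where $W$ is the $3$-dimensional Weil representation. On $W$ the element $-1$ acts as $\operatorname{diag}(-1,-1,1)$, and an element $u$ of order $3$ as $\operatorname{diag}(1,\om,\om)$, where $\om$ is a primitive cube root of unity. The transposition $s\in\fS_2$ acts as minus the flip. Put
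$$\iota=(-1,-1),\qquad t=(1,-1),\qquad j=st,\qquad\rho=(u,u).$$
The diagonal quaternion group and the dihedral group $\langle s,t\rangle$ generate $Q=2^{1+4}_-$, and $H$ is the normalizer of $Q$. The group $H/Q=\fA_5$ acts irreducibly on $Q/\langle\iota\rangle$, with orbits of lengths $5$ and $10$ on the nontrivial characters \cite{At}. Both $H$ and $\Gamma$ are perfect. Let $\sigma\in H$ have order $5$.

Besides $1$ and $\iota$, the group $Q$ has $10$ elements conjugate in $Sp_4(3)$ to $t$, and $20$ conjugate to $j$. The coset $\sigma Q$ consists of $16$ conjugates of $\sigma$ and $16$ of $\iota\sigma$. The coset $\rho Q$ consists of four conjugates of each $\rho y$, $y\in\langle s,t\rangle$. For the four noncentral involutions $y$, two of the $\rho y$ have the eigenvalues of $\rho t$, and two have the complex conjugate eigenvalues.

A nonzero vector of $\FF_3^4$ has a stabilizer of order $\le2$ in $Q$, and is not fixed by elements of order $5$. Hence $H$ is transitive on the $80$ nontrivial characters of $E$.

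For $3\nmid k$ write $R_k=R_1\otimes M_k$ or $R_k=R_1^*\otimes M_k$, according as $k\equiv1$ or $2\pmod3$. Here $M_k$ is an $H$-module, whose submodules correspond to the $\Gamma$-submodules of $R_k$. Similarly, write $\Lambda^4R_1=R_1\otimes M'$. Expanding the second column below gives the traces that we need.
$$\begin{array}{c|l|rrrr}
g&\det(1-xg)&M_2&M_4&M_5&M'\\ \hline
1&(1-x)^9&5&55&143&14\\
\iota&(1-x)(1-x^2)^4&5&15&15&6\\
t&(1-x)^3(1+x)^6&-3&-13&23&2\\
j&(1-x)(1-x^4)^2&1&3&3&-2\\
\sigma&(1-x^5)^2/(1-x)&&&-2&\\
\iota\sigma&(1-x^{10})/(1+x)&&&0&\\
\rho&(1-x^3)^4/(1-x)^3&&4&-4&\\
\iota\rho&(1-x)(1+x^2+x^4)^2&&0&0&\\
\rho t&(1+x)(1+\om x)^2(1-\om^2x^2)(1-\om x^2)^2&&&2\om^2&\\
\rho j&(1-x)(1+x^4+x^8)&&&0&
\end{array}$$

\begin{lemma}\label{modules}
The following hold for the group $\Gamma$.
\begin{enumerate}
\item[(i)] $R_2$, $R_3^E$ and $\Lambda^7R_1$ are irreducible, of dimensions $45$, $5$, $36$.
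\item[(ii)] The submodules of $R_4$ have dimensions divisible by $45$. None of those of dimension $45$ occurs in $\Lambda^4R_1$.
\item[(iii)] Every irreducible constituent of $M_5$ or of $R_6^E$ has dimension divisible by $4$ or by $5$.
\item[(iv)] $d(\Gamma)>9$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are three kinds of irreducible $H$-modules. Those with trivial action of $Q$ are $\fA_5$-modules. The other ones with $\iota=1$ have dimension divisible by $5$. Those with $\iota=-1$ have the form $V_-\otimes Y$, where $V_-\subset R_1$ is the $4$-dimensional eigenspace of $\iota$ and $Y$ is an $\fA_5$-module. Note also that multiplication maps $M_{3k-1}=(R_1\otimes R_{3k-1})^E$ onto $R_{3k}^E$.

(i) The table gives $M_2^Q=0$, so $M_2\simeq R_3^E$ is irreducible. The trace of $\iota$ on $\Lambda^7R_1$ is $-4$, so $\Lambda^7R_1=R_1\otimes V_-$.

(ii) We have $\dim M_4^Q=(55+15-130+60)/32=0$. The part of $M_4$ with $\iota=-1$ is $V_-\otimes Y$ with $\dim Y=5$. The element $\rho$ has trace $2$ on this part and $-2$ on $V_-$. So it has trace $-1$ on $Y$, and $Y$ is irreducible. A $5$-dimensional submodule of $M_4$ has the same $Q$-weights as $M_2$, and the scalar product of $M_2$ and $M'$ over $Q$ is $(70+30-60-40)/32=0$.

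(iii) Averaging over $Q$, $\sigma Q$ and $\rho Q$, we find that $M_5^Q$ has dimension $14$ and that $\sigma$ and $\rho$ both have trace $-1$ on it. So its constituents have dimensions $4,5,5$.

(iv) Semiinvariants of $\Gamma$ are invariants, and their degrees are divisible by $3$. By (i) and (iii), only degree $9$ remains. The traces on $R_9^E$ are the averages of $\chi_9$ over the cosets of $E$. For $1,\iota,j,t$ they are
$$\tfrac1{81}(24310+80\cdot10)=310,\qquad70,\qquad6,\qquad\tfrac19(-434-8\cdot2)=-50.$$
In the last case, eight ninths of the coset have $\det(1-xg)=(1-x^3)(1+x^3)^2$. As $310+70+120-500=0$, even $Q$ has no invariants in $R_9^E$.
\end{proof}

\begin{proposition}\label{subgroups}
Let $K\subset Sp_4(3)$. If $G=E\rtimes K$ is primitive and $d(G)>9$, then $K$ is $Sp_4(3)$ or a conjugate of $H$.
\end{proposition}

\begin{proof}
The maximal subgroups of $Sp_4(3)$ are two parabolic subgroups, $SL_2(3)\wr\fS_2$, $2.\fS_6$ and $H$ \cite{At}. A parabolic subgroup gives a noncentral normal abelian subgroup, contrary to primitivity. The wreath product preserves the determinant on $W\otimes W$ up to a factor.

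The $PSp_4(3)$-module $\Sym^2(R_3^E)$ is irreducible of dimension $15$ \cite{At}, so it embeds in $R_6$. Hence $d(G)\le6$ whenever $R_3^E$ is an orthogonal representation of $K$. This excludes $K\subset2.\fS_6$. It also excludes proper subgroups of $H$ that map onto $\fA_5$, since they meet $Q$ inside $\langle\iota\rangle$.

Finally, the $Q$-invariants in $\Sym^2(R_3^E)$ form a $5$-dimensional $\fA_5$-module, irreducible by Lemma \ref{modules}(iii). Every proper subgroup of $\fA_5$ has an eigenvector in it.
\end{proof}

\begin{proposition}\label{lct}
We have $\lct(\Gamma_0)\ge\lct(\Gamma)\ge10/9$.
\end{proposition}

\begin{proof}
{\it Step 1: the center.} Suppose that $\lct(\Gamma)<10/9$. By \cite[Lemma 2.8]{CS1} there is an invariant log canonical pair $(\PP^8,D)$ with $\deg D<10$ whose locus of log canonical singularities $Z$ is the disjoint union of the translates of one minimal center. Nadel vanishing gives
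\begin{equation}\label{nadel}
H^i(\II_Z(k))=0\qquad(i\ge1,\ k\ge1).
\end{equation}
Thus $R_1=H^0(\OO_Z(1))$. The group $\Gamma$ is primitive, because $R_2$ is irreducible. So $Z$ is irreducible, of dimension $r\ge1$. By Kawamata's subadjunction \cite{Ka}, $Z$ is normal with rational singularities, and $K_Z\cdot\Pi^{r-1}<\deg Z$ for a hyperplane section $\Pi$.

Let $A=R/I$ be the coordinate ring of $Z$ and $p_Z$ its Hilbert polynomial. Put
$$c=8-r,\qquad\delta=r+1,\qquad q_k=\dim I_k,\qquad b_i=h^i(\OO_Z)\quad(i\ge1).$$
By \eqref{nadel}, $\dim A_k=p_Z(k)$ for $k\ge1$. So the numerator
$$\sum h_kx^k=(1-x)^{-c}-(1-x)^\delta\sum q_kx^k$$
of the Hilbert series has degree $\le\delta$, and
$$h_\delta=(-1)^r(p_Z(0)-1)=b_r-b_{r-1}+\dots\pm b_1.$$
By Riemann--Roch, $K_Z\cdot\Pi^{r-1}=\sum(2k-\delta)h_k$. Therefore
\begin{equation}\label{genus}
\Sigma:=\sum(2k-\delta-1)h_k<0.
\end{equation}

{\it Step 2: two further restrictions.} By \eqref{nadel} and Kodaira vanishing on $Z$, the local cohomology $H^i_{\mathfrak m}(A)$ vanishes for $i\le1$. For $2\le i<\delta$ it has dimension $b_{i-1}$ and is concentrated in degree $0$. Hence $A$ is a Buchsbaum ring \cite{Sc}. Let $h'_k$ be the Hilbert function of its quotient by $\delta$ general linear forms. Schenzel's formula (\cite{Sc}; it follows from \cite[Lemma 2.5]{NS}) and the socle theorem \cite[Theorem 2.2]{NS} give
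\begin{align}
h'_k&=h_k+\tbinom\delta k(b_{k-2}-b_{k-3}+\dots\pm b_1)&&(k\le\delta),\label{sch}\\
\tbinom\delta kb_{k-1}&\le h'_k\le\tbinom{c+k-1}k&&(2\le k<\delta).\label{socle}
\end{align}

Next, the Koszul complex $0\to\II_Z\to V\otimes\II_Z(1)\to\Lambda^2V\otimes\II_Z(2)\to\cdots$ is an acyclic resolution by \eqref{nadel}. So $H^i(\OO_Z)=H^{i+1}(\II_Z)$ is a subquotient of $\operatorname{Hom}(\Lambda^{i+2}R_1,I_{i+2})$ for $1\le i\le6$. All $\Gamma$-modules of dimension $\le2$ are trivial. Consequently,
\begin{equation}\label{koszul}
\text{if $b_i=1$ or $2$, then $\Lambda^{i+2}R_1$ and $I_{i+2}$ have a common constituent.}
\end{equation}

{\it Step 3: $q_3=0$.} We have $q_1=q_2=0$. If $c=1$, then $Z$ is a hypersurface of degree $\le9$, contrary to Lemma \ref{modules}(iv). If $c=7$, then $h=(1,7,28)$, contrary to \eqref{genus}. So $2\le c\le6$. By \eqref{sch} and \eqref{socle},
$$q_3\le\tbinom{c+2}3+\tbinom\delta3\tbinom{c+1}2\big/\tbinom\delta2<80.$$
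Hence $I_3=0$ or $I_3=R_3^E$. Assume the latter.

A noncentral element $e\in E$ fixes three planes pointwise, and $R_3^E$ restricts to the Hesse pencil on each of them. So the fixed locus $Z^e$ is finite. Choose an $e$-invariant cubic with no zeros on $Z^e$. Then $e$ acts freely on the divisor $Y\subset Z$ which it cuts out, so $e$ has trace $0$ on the Euler characteristic of every $\OO_Y(3k)$. Thus the trace of $e$ on $A_{3k}$ does not depend on $k\ge1$; it equals $\chi_3(e)-5=-2$. The $80$ nontrivial characters of $E$ occur in $A_{3k}$ with equal multiplicities. Hence $p_Z(3k)\equiv-2\pmod{81}$ for $k\ge1$, and by periodicity for $k=0$.

If $r\le4$, then
$$p_Z(6)=5p_Z(0)-24p_Z(1)+45p_Z(2)-40p_Z(3)+15p_Z(4).$$
Since $9$ divides $p_Z(1)$, $p_Z(2)$ and $p_Z(4)$, we get $-2\equiv70\pmod{27}$, which is false. If $c\le3$, then $b_1=b_2=0$ by \eqref{socle}. For $c=2$ this gives $h'_3=-1$. For $c=3$ it gives $0\le h'_4=45-q_4\le15$, so $h'_4=0$ by Lemma \ref{modules}(ii). Then $h'_5=h'_6=0$, $b_3=b_4=0$ and $h_6=0$. So $p_Z(0)=1$, again a contradiction.

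{\it Step 4: the five codimensions.} Now $h_k=\binom{c+k-1}k$ for $k\le3$, and \eqref{sch} forces $b_1=0$. Recall that $45\mid q_4$, and that $q_5=0$ or $q_5\ge36$. We use \eqref{sch} and \eqref{socle} throughout.

If $c=6$, then $h=(1,6,21,56)$ and $\Sigma>0$.

If $c=5$, then $\Sigma=3h_4$ and $h_4=70-q_4$, so $h_4\le-20$. But $h_4\ge-b_2$ and $4b_2\le35$.

If $c=4$, then $b_2\le2$ and $0\le h'_4=35-q_4+5b_2\le35$. If $q_4\ne0$, then $q_4=45$ and $b_2=2$, which contradicts \eqref{koszul} and Lemma \ref{modules}(ii). If $q_4=0$, then $b_2=0$, $h_5\ge-b_3\ge-7$, and $\Sigma=28+4h_5\ge0$.

If $c=3$, then $b_2=0$, $q_4=0$ and $b_3\le1$. From $0\le h'_5=21-q_5+6b_3\le21$ we get $q_5=b_3=0$. Then $h_6\ge-b_4\ge-3$ and $\Sigma=28+5h_6>0$.

If $c=2$, then $b_2=b_3=b_4=0$, $q_4=q_5=0$, $q_6\le7$ and $b_5\le1$. Moreover,
$$q_7=7q_6+8-h_7,\qquad q_8=7q_7-21q_6+9.$$
Since $9$ divides $q_7$ and $q_8$, we have $q_6\in\{0,3,6\}$. As $q_6<80$, the space $I_6$ lies in $R_6^E$, and Lemma \ref{modules}(iii) gives $q_6=0$. Now $\Sigma=6h_7=6(b_6-b_5)$, so $b_5=1$, $h_7=-1$ and $q_7=9$. This contradicts \eqref{koszul}, because $\Lambda^7R_1$ is irreducible of dimension $36$.
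\end{proof}

\section{Semiinvariants of quasisimple groups}\label{s-simple}

\begin{theorem}\label{simple}
Let $L\subset GL_n(\CC)$, $n\ge7$, be a finite irreducible quasisimple group, and let $G$ be its normalizer. Then $d(G)\le n$.
\end{theorem}

The proof occupies this section. We write $W=R_1$, $\chi=\chi_1$ and $S=L/Z(L)$. The group $G/\CC^*L$ embeds in the stabilizer of $\chi$ in $\operatorname{Out}(S)$. When it is cyclic, an invariant of $L$ of degree $\le n$ suffices, by Lemma \ref{extend}. If $W$ is orthogonal, its unique invariant quadric gives $d(G)=2$. So we assume that $W$ is not orthogonal.

\subsection{Sylow normalizers}
Let $F$ be any finite group acting irreducibly on $W$. Let $P$ be a Sylow $\ell$-subgroup of $F$, with centralizer $C$ and normalizer $N=P\rtimes K$. Realize $W$ by a lattice $M$ over a sufficiently large complete discrete valuation ring of residue characteristic $\ell$. We take for $M$ a quotient of an indecomposable projective lattice, so that its reduction is indecomposable. Write
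$$M|_N=X\oplus\bigoplus_{u\in P}uU,$$
where $U$ is a $K$-lattice and $X$ has no projective summands. If $|P|$ divides $n$, then $M$ is projective and $X=0$.

The next lemma rests on a special case of the Burry--Carlson--Puig theorem. See \cite{Al} for this and for the other facts on modular representations used below.

\begin{lemma}\label{lift}
Let $y\in\Sym^kU$ be a semiinvariant of $K$, and put $f=\prod_{u\in P}uy$. If $\rk X=1$, we may also multiply $f$ by a power of a generator of $X$. If the character of $N$ on $f$ extends to a linear character $\psi$ of $F$, then $F$ has a semiinvariant of degree $\deg f$ with character $\psi$.
\end{lemma}

\begin{proof}
As $\ell\nmid|K|$, we may scale $y$ so that it spans a direct $K$-summand. Then $f$ spans a direct $N$-summand of $\Sym M$. Let $f^*$ be the projection onto this summand, with $f^*(f)=1$. The terms of $\sum_{g\in F/N}\psi(g)^{-1}f^*(gf)$ are constant on the $P$-orbits in $F/N$, and $P$ fixes only one coset. So the sum is $1$ modulo $\ell$, and $\sum\psi(g)^{-1}gf\ne0$.
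\end{proof}

\subsection{}\label{regular}
Call $\ell$ {\it regular} if $P$ is cyclic, $C$ is abelian and is the centralizer of every nontrivial element of $P$, and $e=[N:C]>1$. Then $N/C$ is cyclic, and distinct conjugates of $P$ meet trivially. By the Green correspondence, the reduction of $X$ is zero or indecomposable. It is therefore uniserial of length $<|P|$, with factors of dimension $\le e$. This has three consequences.
\begin{enumerate}
\item[(1)] If $n\ge e|P|$, then $U\ne0$. In particular, if $n\ge|N|$, then $F$ has an invariant of degree $|N|$.
\item[(2)] If $K$ is abelian and $n=k|P|+r$, $0\le r<|P|$, then $\rk U=k$ and $\rk X=r$.
\item[(3)] As a representation of $K$, the space $W^P$ is the sum of $U$ and at most one irreducible representation.
\end{enumerate}

\begin{lemma}\label{tests}
Let $F$ be perfect, $\ell$ regular and $K$ abelian. Then $F$ has an invariant of degree $\le n$ in each of the following cases:
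\begin{enumerate}
\item[(a)] $k\ge\exp K$;
\item[(b)] $r=1$ and $n\ge\exp K$;
\item[(c)] $r\le1$ and $k(|P|-1)/e$ is even.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (b), apply Lemma \ref{lift} to a power of an eigenvector in $U$ or in $X$. In case (c), the $P$-translates of an eigenbasis of $U$, together with a basis of $X$, form a basis in which $N$ is monomial. The product of its elements has character $\det\cdot\operatorname{sgn}$. Here $\det=1$, the sign is trivial on $C$, and a generator of $N/C$ has sign $(-1)^{k(|P|-1)/e}$.
\end{proof}

\begin{lemma}\label{selfdual}
Let $\ell$ be regular and $W^P$ self-dual. Suppose that $X=0$, or that $U$ has at least two irreducible constituents. Then $F$ has an invariant of degree $4|P|$, and one of degree $2|P|$ if $K$ is abelian.
\end{lemma}

\begin{proof}
By \ref{regular}(3), some irreducible constituent of $U$ has its dual in $U$. This gives a quadratic $K$-invariant, unless the constituent is symplectic. In that case the weights of $C\cap K$ on it have multiplicity one, since $N/C$ is cyclic. If $x_i,x_i'$ is a symplectic basis of weight vectors, then $\sum(x_ix_i')^2$ is invariant. Apply Lemma \ref{lift}.
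\end{proof}

The module $W^P$ is self-dual if $\chi$ is real on $N$. When $C=P\times Z(F)$, it is enough that $\chi$ be real on $K$.

\subsection{Alternating groups}
Let $S=\fA_m$, $m\ge10$. Suppose first that $L=S$. Then $W$ is one half of a representation of $\fS_m$ with a symmetric Young diagram. The character $\chi$ is nonreal, and only on the cycle type given by the diagonal hooks. This does not occur for $m=10$. For $m\ge11$ there are two primes in $(m/2,m]$, and at most one hook is longer than $m/2$. Choose such a prime $\ell$ which is not a hook length. Then $X=0$ and $\chi$ is real on $N$. The group $K$ has a subgroup of index $\le2$ which is the product of $\fA_{m-\ell}$ and a cyclic group. This subgroup has no irreducible symplectic representations, so it has a quadratic invariant on $U$. Hence $K$ has a quartic one, and $d(G)\le4\ell\le m(m-3)/2\le n$.

Now let $L=2.\fA_m$, so that $n\ge2^{\lfloor m/2\rfloor-1}$. We claim that $|\chi(g)|\le n/\sqrt2$ for noncentral $g$. If the cycles of $g$ have distinct odd lengths, then $|\chi(g)|^2\le|C_S(g)|\le3^{m/3}\le n^2/2$. Otherwise $g$ has a conjugate $g'$ such that $g^{-1}g'$ lies over a double transposition: conjugate by a suitable transposition, or inside $\fA_4$ if $g$ lies over a $3$-cycle. Then $\chi(g^{-1}g')=0$. So $g$ and $g'$ are orthogonal unitary matrices for the trace form, and the claim is Bessel's inequality for the identity matrix.

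Lemma \ref{molien} with $t=5/9$ now applies when $2\sqrt n\,m!<1.186^n$. This holds if $m=10$ and $n\ge112$; if $m\le12$ and $n\ge144$; if $m\le19$ and $n\ge256$; and always if $m\ge20$. By \cite{At} and the branching rule, there remain the basic spin representations for $m\le17$, and the degrees $48$ and $64$ for $m=10$.

The basic ones for $m=10,16,17$ are orthogonal. For $m=12,13$ use Lemma \ref{selfdual} with $\ell=11$, and for $m=14,15$ with $\ell=13$; here $K$ is abelian. For $m=10$ and $n=48,64$ use it with $\ell=7$; here the irreducible $K$-modules have dimension $\le2$. In all these cases $\chi$ is real on $N$. For $m=11$, $V$ is a half-spin representation of $Spin_{10}$. Its quadratic map to $\CC^{10}$ has the isotropic cone as image. The invariant cubic of $\fA_{11}$ pulls back to a nonzero sextic.

\subsection{Groups of Lie type}\label{lie}
All representations of the simple groups $Sp_{2m}(2^f)$, ${}^3D_4(q)$ and $\Omega_8^\pm(2)$ are orthogonal \cite{Vi}. For ${}^2B_2(q)$, ${}^2G_2(q)$ and ${}^2F_4(q)$ with $q\ge8$, take $\ell$ dividing the order of the torus
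$$q-1,\qquad q-\sqrt{3q}+1,\qquad q^2-\sqrt{2q^3}+q-\sqrt{2q}+1,$$
respectively. It is regular, with $e=2,6,12$. The bounds $n\ge(q-1)\sqrt{q/2}$, $q(q-1)$, $q^4(q-1)\sqrt{q/2}$ of \cite{LS,At} give $n\ge|N|$, so \ref{regular}(1) applies. Exceptional covering groups are postponed to \ref{small}.

For the other types, replace $L$ by the simply connected group over $\FF_q$ which covers it. Let $h\ge3$ be the Coxeter number. Put $\epsilon=-1$ for unitary groups and $\epsilon=1$ otherwise. By Zsigmondy's theorem there is a prime $\ell$ modulo which $\epsilon q$ has order $h$, unless $(\epsilon q,h)=(2,6)$. This prime is regular, $C$ is a maximal torus, $N/C$ is generated by a Coxeter element, and $|P|$ divides the cyclotomic value $\Phi_h(\epsilon q)$; see \cite{Sp} and \cite[\S3.5]{GM}.

Put $\tau=(2,|Z(L)|)$. Let $a$ be the least index of a cyclic subgroup in the group of field and graph automorphisms. For untwisted $D_4$ we have $a\le6$, with $a=2$ for prime $q$. Otherwise $a=1$, except that $a=2$ for the untwisted types $A$, $D$, $E_6$ when $q$ is a square.

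\begin{lemma}\label{coxeter}
If $n\ge a\tau h|P|$, then $d(G)\le a\tau h|P|$.
\end{lemma}

\begin{proof}
Let $L\subset\tilde L$ come from the standard embedding in a group with connected center, and let $F$ be the stabilizer of $\chi$ in $\tilde L$. By Lusztig's multiplicity-freeness theorem \cite[Theorem 1.7.15]{GM}, $W$ extends to $F$. Let $G_0$ be generated by the image of $F$ and the scalars. It consists of the elements of $G$ that induce inner-diagonal automorphisms.

We work in $F$, where $\ell$ is still regular. Let $\sigma\in K\cap L$ lift the Coxeter element. By \ref{regular}(1) there is an eigenvector $x\in U$ of $C\cap K$. Put $y=\prod_{i=0}^{h-1}\sigma^ix$. An element $c\in C\cap K$ acts on $y$ as $\nu(c)=\prod_i\sigma^{-i}c\sigma^i$ acts on $x$. A Coxeter element has no eigenvalue $1$, so $\nu(c)$ is central, and trivial for $c\in L$. The element $\sigma$ acts on $y$ as $\sigma^h$ acts on $x$. It is well known that $\sigma^h$ is the value at $-1$ of the sum of the positive coroots. So it is central, of order dividing $\tau$.

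Lemma \ref{lift}, applied to $y^\tau$, gives a semiinvariant of $G_0$ of degree $\tau h|P|$. Its character is trivial on $L$ and is the scalar $\nu(c)^{\tau|P|}$ on the centralizer of $P$. This description is invariant under $G=L\,N_G(P)$. Apply Lemma \ref{extend}.
\end{proof}

For even $h$ we have $\tau|P|\le|(\epsilon q)^{h/2}+1|$. For $SL_m(q)$ and $SU_m(q)$ put $T=(q^m-\epsilon^m)/(q-\epsilon)$; then $|P|\le T/(m,q-\epsilon)$. The next table gives lower bounds for $n$ when $W$ is not a Weil representation \cite{TZ,LS}. Outside the last column, the bound is valid and is at least $a\tau h|P|$. (For $h=6$, $q=5$, $\epsilon=1$, note that $|P|=7$.)
$$\begin{array}{l|l|l}
L&n\ge&\text{exceptions}\\ \hline
SL_3(q)&(q-1)^2(q+1)/(3,q-1)&q\le4\\
SU_3(q)&(q-1)T/(3,q+1)&q=3\\
SL_4(q),\ SU_4(q)&(q-1)(q^3-1)/(2,q-1)&q\le3\\
SL_m(q),\ SU_m(q),\ m\ge5&T(q^{m-1}-q^2)/(q^2-1)&SL_5(2),\ SU_5(2),\\
&&SL_6(2),\ SL_6(3)\\
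Sp_{2m}(q),\ m\ge2,\ q\text{ odd}&(q^m-1)(q^m-q)/(2q+2)&Sp_4(q),\ q\le9;\ Sp_6(3)\\
Spin_{2m+1}(q),\ m\ge3,\ q\text{ odd}&(q^m-1)(q^m-q)/(q^2-1)&Spin_7(3)\\
Spin^\pm_{2m}(q),\ m\ge4&(q^m+1)(q^{m-1}-q)/(q^2-1)&m=4,\ q=2\\
G_2(q)&q(q^2-1)&q\le4\\
F_4,\ E_6,\ {}^2E_6,\ E_7,\ E_8&q^{h-4}&
\end{array}$$

\subsection{Weil representations and $SL_2(q)$}\label{weil}
We refer to \cite{Ge} for Weil representations. The nonorthogonal representations of $SL_2(q)$ occur for odd $q$. They are Weil representations, of degree $(q\pm1)/2$, or faithful representations of degree $q\pm1$.

\subsubsection*{Linear groups}
The nonorthogonal Weil representations of $SL_m(q)$, $m\ge3$, and the representations of degree $q+1$ for $m=2$, have $n=T$. They extend to monomial representations of $GL_m(q)$ with entries in $\mu_{q-1}$. The form $\sum x_i^{q-1}$ is invariant under $\mu_{q-1}\cdot GL_m(q)$, which is normal in $G$. So $d(G)\le2(q-1)\le n$ for $m\ge3$, and $d(G)\le q-1$ for $m=2$.

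\subsubsection*{Two families in rank one}
Consider $n=q-1$, $q\ge9$, extended to a projective representation of $PGL_2(q)$. Consider also $n=(p-1)/2$ for $PSL_2(p)$, with $p\ge17$ prime. By Lemma \ref{extend} it suffices to show that $\sum\varphi(g)\ne0$ over these groups.

A split torus is cyclic of order $n$ and acts by its regular representation. An element of order $n/i$ in it has $\varphi=(-1)^{n-i}\binom{2i-1}i$. As in Proposition \ref{heis}, the negative terms are outweighed by those of their squares, except for involutions. Every involution has $|\varphi|=\binom{n-1}{\lfloor n/2\rfloor}$.

A nonsplit torus acts by its regular representation with two characters removed in the first family, and one in the second. So $\varphi$ vanishes on its elements of order $\ge3$, except for the orders $3$ and $4$ in the first family, where $|\varphi|\le4^{(n-1)/3}$.

For unipotent $u\ne1$, with $p$ the characteristic, $\det(1-xu)^{-1}$ equals
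$$\frac{1-x}{(1-x^p)^{q/p}}\qquad\text{or}\qquad\frac{(1-x)\prod_r(1-\zeta^rx)}{1-x^p},$$
respectively, where $r$ runs over the nonsquares. So $\varphi(u)=0$, or $|\varphi(u)|\le(1+\sqrt p)/2$. It remains to observe that $\binom{2n-1}n$ exceeds
$$q^2\Bigl(\tbinom{n-1}{n/2}+2\cdot4^{(n-1)/3}\Bigr),\quad\text{resp.}\quad\tfrac{p(p+1)}2\tbinom{n-1}{\lfloor n/2\rfloor}+(p^2-1)\tfrac{1+\sqrt p}2,$$
for $q\ge11$, resp.\ $p\ge17$. For $q=9$ the nonsplit torus has order $10$, and $6435>81\cdot35$ suffices.

\subsubsection*{Symplectic groups}
The Weil representations of $Sp_{2m}(q)$, $m\ge1$, are the restrictions of those of $Sp_{2k}(p)$, $p^k=q^m$, on the even and the odd functions on $\FF_p^k$. The diagonal automorphism does not fix them, so $G/\CC^*L$ is cyclic. On even functions the quartic $f_\cC$ of \ref{codes} is nonzero, since it contains $x_0^4$.

For odd functions only $k\ge2$ remains. If $4\mid d$, the characteristic functions of the self-dual codes span the $SL_2(p)$-invariant functions on $\FF_p^d$ \cite{NRS}. Indeed, an invariant function $\phi$ is supported on isotropic vectors, is constant on punctured lines, and equals its Fourier transform. So for an isotropic subspace $J$, the sum of $\phi$ over $J^\perp$ is a positive multiple of its sum over $J$. If $\phi$ has zero sum over every $\cC$, then summing over all $\cC\supset J$ with $\dim J\le1$ gives $\sum_J\phi=0$. Hence $\phi=0$.

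Thus, if $SL_2(p)$ has an invariant of degree $d\equiv0\pmod4$ on odd functions, then some $f_\cC$ of degree $d$ is nonzero on odd functions for $k=1$. It stays nonzero for every $k$, as one sees on functions supported on a line. For $p=3,5$ take $d=12\le n$. For $p\ge7$ there is an invariant of degree $d_0\le\max(4,(p-1)/2)$: Klein's quartic and cubic for $p=7,11$, a quartic for $p=13$ \cite[\S3]{CS2}, and the one found above for $p\ge17$. Take $d=4d_0\le(p^2-1)/2\le n$.

\subsubsection*{Unitary groups}
The Weil characters of $GU_m(q)$, $m\ge3$, are
$$\zeta_i(g)=\frac{(-1)^m}{q+1}\sum_{\xi^{q+1}=1}\xi^i(-q)^{\dim\ker(g-\xi)},\qquad0\le i\le q.$$
They have degree $T$ for $i\ne0$, and $T+(-1)^m$ for $i=0$. The quotient of $G$ by $\CC^*GU_m(q)$ is cyclic.

Let $m$ be even. Then $\zeta_0$ is orthogonal. Lemma \ref{coxeter} applies if $|(-q)^{m/2}-1|\ge m(q+1)$. This leaves $U_4(2)$, $U_4(3)$, $U_6(2)$, treated in \ref{small}, and $U_4(4)$, $U_8(2)$. For the last two, $n=51$ or $85$ and $\ell=17$. The cyclic group $C$ of order $n$ acts by its regular representation, and the element $\sigma$ of Lemma \ref{coxeter} fixes only the trivial weight. As $\sigma$ is unipotent, $\chi(\sigma)$ is rational, so $\sigma$ acts on this weight line by $\pm1$. Lemma \ref{lift} gives an invariant of degree $34$.

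Let $m$ be odd and $i\ne0$. Take $F=GU_m(q)$ and $\ell$ as in \ref{lie}. Then $X=0$, and $N$ is monomial in a basis of eigenvectors of $C\cap K$. It permutes the coordinate lines through a group of odd order. So the product of the coordinates has character $\det$, and Lemmas \ref{lift} and \ref{extend} apply.

Let $m$ be odd and $i=0$. Take $F=PGU_m(q)$; the character $\zeta_0$ is rational, of degree $q(q^{m-1}-1)/(q+1)$. If $m\ge5$ or $(m,q)=(3,4)$, choose $\ell$ modulo which $-q$ has order $m-1$. It is regular and $X=0$. Also $4|P|\le n$, except for $U_5(2)$, treated in \ref{small}. So Lemma \ref{selfdual} applies. For $(m,q)=(3,5)$ use the same lemma with $\ell=7$ and $|K|=9$. For $m=3$, $q\ge7$, use Lemma \ref{molien} with $c=q$, $|PG|<q^8$ and $t=1/\sqrt2$.

\subsection{The remaining groups}\label{small}
If $S$ is sporadic, then $L$ has an invariant of degree $\le n$, since $n\ne6$ (\cite[proof of Theorem 14]{CS3}, \cite{CS4}), and $\operatorname{Out}(S)$ is cyclic.

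Up to isomorphism, all groups not yet treated are in the table below. Here $L$ acts faithfully and $z=|Z(L)|$. Each listed prime is regular, with $C=P\times Z(L)$, so $K$ is abelian. The degrees $n\ge B$ are settled by Lemma \ref{coxeter} or Lemma \ref{tests}(a). For the latter, $\exp K$ divides $ze$. For $U_4(3)$, $U_6(2)$ and $\Omega_7(3)$ we also have $9\nmid\exp K$, because the subgroup $P\rtimes3$ of $S$ lies in $L_2(7)$ or $L_3(3)$, whose multipliers are prime to $3$.

By \cite{At,HM}, every representation with $7\le n<B$ is orthogonal, was settled in \ref{weil}, or has its degree in the last column. Lemma \ref{tests}(c) applies to the unmarked degrees. The mark $b$ refers to Lemma \ref{tests}(b), the mark $s$ to Lemma \ref{selfdual}, and the starred degrees are treated afterwards.
$$\begin{array}{l|c|c|c|l}
S&z&B&(|P|,e)&n\\ \hline
\fA_6&3,6&\infty&(5,2)&9^*,\ 12^*,\ 15\\
\fA_7&\text{any}&\infty&(5,4)&10,\ 20\\
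&&&(7,3)&14,\ 15,\ 21,\ 24^*,\ 36\\
\fA_8&1,2&42&(7,3)&21^s,\ 24^s\\
\fA_9&1,2&84&(7,6)&21^s,\ 48^s,\ 56^s\\
L_3(3)&1&39&(13,3)&16^*,\ 26\\
L_3(4)&1,3&42&(7,3)&15\\
&\text{even}&\infty&(5,2)&10,\ 20,\ 60,\ 80,\ 90,\ 120\\
&&&(7,3)&8,24^*,28,36,42,48^*,56,64,84\\
L_4(3),\ L_6(3)&1,2&40,\ 84&&\text{none}\\
L_5(2),\ L_6(2)&1&155&(31,5)&124\\
U_3(3)&1&21&(7,3)&14\\
U_4(3)&1,2,4&40&(5,4)&20\ \ (20^s\text{ if }z=2)\\
&3,6,12&7z&(7,3)&15,\ 36\\
U_5(2)&1&55&(11,5)&10^*,\ 44\\
U_6(2)&\text{any}&42\,(2,z)&(7,6)&21^*,\ 56\\
PSp_4(3)&1,2&20z&(5,4)&10,\ 20,\ 36^b\\
PSp_4(5)&1,2&\infty&(13,4)&(n\ge40)^s\\
PSp_4(7)&1,2&200&(25,4)&126,\ 150,\ 175\\
PSp_4(9)&1,2&\infty&(41,4)&(n\ge288)^s\\
PSp_6(3)&1,2&84&(13,6)&78\\
Sp_6(2),\ \Omega_8^+(2)&2&84&(7,6)&64^b\\
\Omega_7(3)&\text{any}&78\,(2,z)&(13,6)&27\\
G_2(3)&1,3&42z&(7,6)&\\
&&&(13,6)&27\\
G_2(4)&1,2&78z&(13,6)&12^*,\ 104\\
{}^2B_2(8)&2&28&(7,2)&\text{none}\\
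{}^2F_4(2)'&1&78&(13,6)&26,\ 27\\
F_4(2),\ {}^2E_6(2)&\text{even}&156z&(13,12)&\text{none}
\end{array}$$

The group $G/\CC^*L$ centralizes $Z(L)$ and fixes $\chi$. By \cite{At}, this makes it cyclic in every case not covered by Lemma \ref{coxeter} or \ref{weil}, with two exceptions. (For $2.L_3(4)$ only the degree $10$ is nonorthogonal.) The exceptions are $Sp_4(9)$, and $2.U_4(3)$ with $n=20$. In both, there is a cyclic subgroup of index $\le2$, and Lemma \ref{selfdual} gives an invariant of degree $\le n/2$.

We turn to the starred degrees.

$3.\fA_6$, $n=9$. This is a tensor product of two $3$-dimensional representations, so the determinant is an invariant cubic.

$6.\fA_6$, $n=12$. The character vanishes on elements of projective order $2,3,4$. On a subgroup of order $5$ it is twice the regular character plus two linear ones. So $|\chi_6|$ is at most $56,10,0,11$ on the orders $2,3,4,5$. Since $\chi_6(1)=12376>45\cdot56+80\cdot10+144\cdot11$, there is an invariant sextic.

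Covers of $\fA_7$ and $L_3(4)$, $n=24,48$. Use Lemma \ref{molien} with $t=1/\sqrt2$ and $c=n/6$.

$L_3(3)$, $n=16$. For $\ell=2$ we have $|P|=16$, $X=0$ and $K=1$. Apply Lemma \ref{lift}.

$2.G_2(4)$, $n=12$. This group lies in $6.Suz\subset SL_{12}(\CC)$, which has an invariant of degree $12$ \cite{CS4}.

$SU_6(2)$, $n=21$. Take $\ell=5$ and $P\subset SU_4(2)$. The restriction of $W$ to $SU_4(2)$ has constituents of degrees $6,5,5,5$. The first is irreducible modulo $5$, and the others have defect zero. By \ref{regular}(2) for $SU_4(2)$, the Jordan type of $P$ on the reduction of $M$ is $(1,5,5,5,5)$. So $\rk X=1$. The group $K$ embeds in $\mu_3\times\mu_4\times GU_2(2)$, which has exponent $12$. Lemma \ref{lift} gives an invariant of degree $12$.

$U_5(2)$, $n=10$. Each of the $165$ transvections $r$ has a $2$-dimensional symplectic fixed space $W_r$. The centralizer of $r$ is solvable, with abelianization of order $3$. So its image in $SL(W_r)$ is trivial, cyclic of order $3$ or binary tetrahedral, and it fixes a unit vector $f_r\in\Sym^6W_r$. Choose the $f_r$ to form one orbit. If $r'\ne r$ commutes with $r$, then $W_{r'}\perp W_r$. Each of the other $128$ transvections $r'$ generates with $r$ a group $\fS_3$, under which $W$ is the sum of two $2$-dimensional representations and six sign characters. The third involution of this group, followed by the projection onto $W_r$, acts on $W_r$ as $-1/2$. Hence $\langle\sum_{r'}f_{r'},f_r\rangle=1+128/2^6\ne0$, and $\sum f_{r'}$ is a nonzero invariant sextic.

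This completes the proof of Theorem \ref{simple}.\qed

\section{The list of exceptional quotients}\label{s-list}

Theorems \ref{main} and \ref{nine} are contained in the following statement.

\begin{theorem}\label{list}
For a finite group $G\subset GL_n(\CC)$, $n\ge2$, without reflections, the following are equivalent:
\begin{enumerate}
\item[(i)] $\CC^n/G$ is exceptional;
\item[(ii)] $R_2$ is irreducible and $d(G)>n$;
\item[(iii)] $G$ is primitive, preserves no Segre variety, and $d(G)>n$;
\item[(iv)] $\lct(G)\ge(n+1)/n$;
\item[(v)] $PG$ is conjugate to one of the following $21$ irreducible groups.
\end{enumerate}
$$\begin{array}{c|l}
n&PG\\ \hline
2&\fA_4,\ \ \fS_4,\ \ \fA_5\\
3&3^2\rtimes Q_8,\ \ 3^2\rtimes SL_2(3),\ \ L_2(7),\ \ \fA_6\\
4&\fA_6,\ \ \fS_6,\ \ \fA_7,\ \ PSp_4(3),\ \ 2^4.\fA_5,\ \ 2^4.\fS_5,\ \ 2^4.\fA_6,\ \ 2^4.\fS_6\\
5&5^2\rtimes SL_2(3),\ \ 5^2\rtimes SL_2(5)\\
6&\fA_7\ (\text{covered by }6.\fA_7),\ \ J_2\\
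9&3^4\rtimes(2^{1+4}_-.\fA_5),\ \ 3^4\rtimes Sp_4(3)
\end{array}$$
Here $3^2$, $2^4$, $5^2$, $3^4$ are the images of the Heisenberg groups. The groups $2^4.\fA_5$ and $2^4.\fS_5$ are those which act irreducibly on the space of Heisenberg-invariant quartics.
\end{theorem}

\begin{proof}
Theorem \ref{known} and Lemma \ref{segre} give (iv)$\Rightarrow$(i)$\Rightarrow$(iii). If $G$ permutes the summands of a nontrivial decomposition $V=\bigoplus V_i$, the quadrics vanishing on $\bigcup V_i$ form a proper nonzero submodule of $R_2$. So do the quadrics containing an invariant Segre variety. Hence (ii)$\Rightarrow$(iii).

For $n\le6$, the implications (iii)$\Rightarrow$(v)$\Rightarrow$(iv) are the results of \cite{Sh,MP,CS1} and of \cite[Theorem 1.14 and \S3]{CS2}. Let $n\ge7$ and assume (iii). By Theorems \ref{reduction} and \ref{simple} and Proposition \ref{heis}, we have $n=9$ and $PE\subset PG\subset P\Gamma_0$ up to conjugation. Proposition \ref{subgroups} then gives (v). Proposition \ref{lct} gives (v)$\Rightarrow$(iv) for $n=9$.

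It remains to see that $R_2$ is irreducible for the groups of the list. For $n=9$ this is Lemma \ref{modules}(i). For the Heisenberg normalizers with $n=3,5$, the multiplicity space of $R_2$ is a Weil representation of degree $2$ or $3$. It is irreducible under $Q_8$ or $SL_2(3)$, respectively. For $n=4$ the Heisenberg group has ten distinct weights on $R_2$, and $\fA_5$ permutes them transitively. For $n=2$ the assertion is clear, and for the remaining groups it follows from their character tables \cite{At}.
\end{proof}

\begin{thebibliography}{NRS}

\bibitem[Al]{Al} J.~L. Alperin, {\it Local representation theory}, Cambridge Univ. Press, 1986.

\bibitem[At]{At} J.~H. Conway, R.~T. Curtis, S.~P. Norton, R.~A. Parker, R.~A. Wilson, {\it Atlas of finite groups}, Oxford Univ. Press, 1985.

\bibitem[BB]{BB} C. Bessenrodt, C. Behns, {\it On the Durfee size of Kronecker products of characters of the symmetric group and its double covers}, J. Algebra {\bf 280} (2004), 132--144.

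\bibitem[CS1]{CS1} I. Cheltsov, C. Shramov, {\it On exceptional quotient singularities}, Geom. Topol. {\bf 15} (2011), 1843--1882.

\bibitem[CS2]{CS2} I. Cheltsov, C. Shramov, {\it Six-dimensional exceptional quotient singularities}, Math. Res. Lett. {\bf 18} (2011), 1121--1139.

\bibitem[CS3]{CS3} I. Cheltsov, C. Shramov, {\it Nine-dimensional exceptional quotient singularities exist}, Proc. G\"okova Geometry-Topology Conf. 2011; arXiv:1110.6782.

\bibitem[CS4]{CS4} I. Cheltsov, C. Shramov, {\it Sporadic simple groups and quotient singularities}, Izv. Math. {\bf 77} (2013), 846--854.

\bibitem[Ge]{Ge} P. G\'erardin, {\it Weil representations associated to finite fields}, J. Algebra {\bf 46} (1977), 54--101.

\bibitem[GM]{GM} M. Geck, G. Malle, {\it The character theory of finite groups of Lie type}, Cambridge Univ. Press, 2020.

\bibitem[GT]{GT} R. Guralnick, P.~H. Tiep, {\it Symmetric powers and a problem of Koll\'ar and Larsen}, Invent. Math. {\bf 174} (2008), 505--554.

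\bibitem[HM]{HM} G. Hiss, G. Malle, {\it Low-dimensional representations of quasi-simple groups}, LMS J. Comput. Math. {\bf 4} (2001), 22--63; corrigenda, {\bf 5} (2002), 95--126.

\bibitem[Ka]{Ka} Y. Kawamata, {\it Subadjunction of log canonical divisors II}, Amer. J. Math. {\bf 120} (1998), 893--899.

\bibitem[LS]{LS} V. Landazuri, G. Seitz, {\it On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra {\bf 32} (1974), 418--443.

\bibitem[MP]{MP} D. Markushevich, Yu. Prokhorov, {\it Exceptional quotient singularities}, Amer. J. Math. {\bf 121} (1999), 1179--1189.

\bibitem[NRS]{NRS} G. Nebe, E. Rains, N. Sloane, {\it Self-dual codes and invariant theory}, Springer, 2006.

\bibitem[NS]{NS} I. Novik, E. Swartz, {\it Socles of Buchsbaum modules, complexes and posets}, Adv. Math. {\bf 222} (2009), 2059--2084.

\bibitem[Pr]{Pr} Yu. Prokhorov, {\it Sparseness of exceptional quotient singularities}, Math. Notes {\bf 68} (2000), 664--667.

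\bibitem[Sc]{Sc} P. Schenzel, {\it On the number of faces of simplicial complexes and the purity of Frobenius}, Math. Z. {\bf 178} (1981), 125--142.

\bibitem[Sh]{Sh} V.~V. Shokurov, {\it Complements on surfaces}, J. Math. Sci. {\bf 102} (2000), 3876--3932.

\bibitem[Sp]{Sp} T.~A. Springer, {\it Regular elements of finite reflection groups}, Invent. Math. {\bf 25} (1974), 159--198.

\bibitem[Th]{Th} J.~G. Thompson, {\it Invariants of finite groups}, J. Algebra {\bf 69} (1981), 143--145.

\bibitem[Ti]{Ti} P.~H. Tiep, {\it The $\alpha$-invariant and Thompson's conjecture}, Forum Math. Pi {\bf 4} (2016), e5.

\bibitem[TZ]{TZ} P.~H. Tiep, A.~E. Zalesskii, {\it Minimal characters of the finite classical groups}, Comm. Algebra {\bf 24} (1996), 2093--2167.

\bibitem[Vi]{Vi} C.~R. Vinroot, {\it Totally orthogonal finite simple groups}, Math. Z. {\bf 294} (2020), 1759--1785.

\end{thebibliography}

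\end{document}
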